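# Unitary representations of finite functional dimension of diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible unitary representations of $\mathrm{Diff}_c(M)$ and of $\mathrm{Diff}_c(M)\ltimes C_c^\infty(M,\mathbb R)$ that can be realized in functions of finitely many variables. They are exactly the representations induced from finite jets at finitely many points. Every other irreducible representation has infinitely many degrees of freedom, and the enveloping algebra of vector fields acts faithfully on each of its domains. We match the classification with the finite-dimensional coadjoint orbits. For compact $M$ we also determine the irreducible representations that have a distribution character.

## 1. Introduction

Let $M$ be a connected, second countable smooth manifold without boundary, of dimension $d\ge1$. Let $D$ be any group between $\mathrm{Diff}_c(M)_0$ and $\mathrm{Diff}_c(M)$, and put
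$$G=D\ltimes C_c^\infty(M,\mathbb R),\qquad \mathfrak g=\mathfrak X_c(M)\ltimes C_c^\infty(M,\mathbb R).$$
A representation of $D$ is a representation of $G$ that is trivial on the functions, so our results cover $D$ as well.

Gjertsen and Schmeding [GS] realized $T^*M$ as a coadjoint orbit of $G$ and recovered its geometric quantization by Kirillov's method. They ask whether the whole description of quantum systems by representations of $G$ can be formulated through the orbit method. They also note that neither Mackey's imprimitivity theory nor distribution characters are available for $G$.

Constructions of representations from finite-dimensional orbits of diffeomorphism groups go back to Kirillov's work of 1974 [K]. We prove the converse: there are no other representations of finite functional dimension.

### 1.1. Definitions

We let $(\phi,f)\in G$ act on $M\times\mathbb R$ by $(x,s)\mapsto(\phi x,s+f(\phi x))$. Jets refer to this action, and supports are regarded as subsets of $M$. For compact $L$, let $G_L$ be the subgroup of elements supported in $L$. Smooth families in $G$ are required to lie locally in some $G_L$. An *isotopy* is a smooth family $(g_t)_{0\le t\le1}$ with $g_0=1$.

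A sequence is *$C^k$-null* if it lies in some $G_L$ and tends to $1$ in $C^k$. A *representation* is a unitary representation $\pi$ on a separable Hilbert space $H$ such that $\pi(g_n)\to1$ strongly for every $C^\infty$-null sequence. Since $G$ is separable, this includes every strongly continuous irreducible unitary representation of the Lie group $G$.

A *domain* is a dense subspace $\mathcal D\subset H$ on which all Stone generators $d\pi(Z)$, $Z\in\mathfrak g$, are defined, which they preserve, and on which they represent the Lie algebra $\mathfrak g$.

Let $\Gamma_N$ be the manifold of $N$-point subsets of $M$. It is connected and $G$-orbits in it are open, so $G$ acts transitively. Fix $\gamma=\{x_1,\dots,x_N\}$, with stabilizer $G_\gamma$. For $k\ge1$ let $G_\gamma^{(k)}$ consist of the endpoints of isotopies whose $k$-jets over $\gamma$ are constant in time. Put
$$J=J_N^k=G_\gamma/G_\gamma^{(k)},\qquad \mathcal J=G/G_\gamma^{(k)}.$$
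Then $J$ is a finite-dimensional Lie group, possibly disconnected, and $\mathcal J\to\Gamma_N$ is a principal $J$-bundle (§2). For $N=0$ we get $J=\pi_0(G)$.

Let $\sigma$ be a continuous unitary representation of $J$ on a separable Hilbert space $K$. Let $\delta(h)$ be the absolute value of the determinant of $h$ on $T_\gamma\Gamma_N$. If $\Psi:\mathcal J\to K$ satisfies
$$\Psi(eh)=\delta(h)^{1/2}\sigma(h)^{-1}\Psi(e)\qquad(h\in J),$$
then $\|\Psi\|^2$ is a density on $\Gamma_N$. The *jet representation* $\pi_{N,\sigma}$ is left translation on the space of measurable $\Psi$ for which this density is integrable.

### 1.2. Results

**Theorem A.** *For an irreducible representation $\pi$ of $G$ the following are equivalent.*

1. *(Finitely many variables.) Some domain embeds linearly in the smooth sections of a finite-rank vector bundle over a finite-dimensional manifold, in such a way that $\mathfrak g$ acts by differential operators of bounded order.*
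2. *(One polynomial relation.) Some domain is annihilated by a nonzero element of the complex enveloping algebra $\mathcal U(\mathfrak X_c(M))$.*
3. *(Finitely many degrees of freedom.) For all sufficiently large $n$, the joint spectral measure of any $n$ commuting elements of $\mathfrak g$ is singular with respect to Lebesgue measure on $\mathbb R^n$.*
4. *$\pi\cong\pi_{N,\sigma}$ for some $N\ge0$ and some irreducible representation $\sigma$ of some $J_N^k$.*

*Every $\pi_{N,\sigma}$ with $\sigma$ irreducible is irreducible. Moreover, $\pi_{N,\sigma}\cong\pi_{N',\sigma'}$ if and only if $N=N'$ and $\sigma\cong\sigma'$ as representations of $G_\gamma$.*

We say that these representations have *finite functional dimension*. Condition (1) is the literal meaning of this traditionally informal term, and (2) and (3) are intrinsic versions of it.

Call the coadjoint orbit of $\ell\in\mathfrak g^*$ *finite-dimensional* if the form $\ell([\cdot,\cdot])$ has finite rank. Call $x\in\operatorname{supp}\ell$ *bare* if near $x$ we have $\ell(X,f)=\eta(X_x)$ for a covector $\eta$. Call two orbits *equivalent* if they have representatives that differ only by the signs of these covectors. For $d\ge2$, equivalent orbits coincide.

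**Theorem B.** *Equivalence classes of finite-dimensional coadjoint orbits of $G$ correspond bijectively to pairs $(N,\mathcal O)$, where $\mathcal O$ is a coadjoint orbit of some $J_N^k$. Here $\mathcal O$ is identified with its pullback to $J_N^{k+1}$. For $M=\mathbb R$ this gives a canonical bijection between these classes and the irreducible representations of finite functional dimension.*

Thus, for every $M$, both sides of the orbit correspondence reduce to the same finite-dimensional groups.

Say that $\pi$ *has a character* if there is a smooth family $s:\mathbb R^m\to G$ such that
$$\pi_s(\psi)=\int\psi(t)\pi(s(t))\,dt$$
is trace class for all $\psi\in C_c^\infty(\mathbb R^m)$. By the closed graph theorem, $\psi\mapsto\operatorname{tr}\pi_s(\psi)$ is then a distribution.

**Theorem C.** *Let $M$ be compact. An irreducible representation of $G$ has a character if and only if it is equivalent to $\pi_{N,\sigma}$ with $N\le1$ and with $\sigma(\psi)$ trace class for all $\psi\in C_c^\infty(J)$.*

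**Example.** The orbit $T^*\Gamma_N$ proposed in [GS, §4] corresponds to the one-point orbit of $\lambda(X,f)=\sum f(x_i)$. The irreducible $\sigma$ with $d\sigma=-2\pi i\lambda$ are the products of $e^{-2\pi i\sum f(x_i)}$ with irreducible representations of $\pi_0(G_\gamma)$. For $M=\mathbb R^2$ this group is the braid group. Taking $N=1$ and the trivial representation of $\pi_0(G_\gamma)$ gives the representation $\rho^1$ of [GS].

We do not compute the unitary duals of the groups $J_N^k$, and we do not classify representations of infinite functional dimension.

### 1.3. Earlier work

Representations of the type $\pi_{N,\sigma}$, their irreducibility and their relation to finitely supported functionals go back to Kirillov [K]; see also Vershik–Gelfand–Graev [VGG]. For the semidirect product they go back to Goldin–Menikoff–Sharp [GMS].

Earlier classification results begin with additional structure. Ismagilov [I1–I3] studied representations with vectors fixed by large subgroups. Shimomura [S1] studied cocycles over configuration spaces under continuity hypotheses. Ismagilov's idea of attaching a dynamical system to a representation through fixed vectors underlies §3, and I claim no priority for Theorem 3.1 in the cases he treats. Similar projections occur in the character theory of full groups [DM].

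There are two recent analogues of Theorem A. Chen and Mann [CM] classified the orbits of actions of diffeomorphism groups on finite-dimensional spaces. For the Witt algebra, proper quotients of the enveloping algebra have finite Gelfand–Kirillov dimension [IS] and satisfy a weak standard identity [Pe]. The corresponding completeness statement for primitive ideals is stated as a conjecture in [Ph].

To my knowledge the following are new: the completeness assertions (1), (2), (3) $\Rightarrow$ (4) of Theorem A, the imprimitivity theorem 5.1, and Theorem C. They assume nothing about fixed vectors, multiplicities, or the restriction of $\pi$ to $C_c^\infty(M,\mathbb R)$.

The proof has three parts. Every representation carries a canonical projection-valued measure on the closed subsets of $M$ (§3). Each of (1)–(3) forces this measure onto finite sets (§4). A representation carried by finite sets is a sum of jet representations (§5).

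## 2. Preliminaries

For open $U\subset M$, let $G(U)$ be the group of endpoints of isotopies supported in a compact subset of $U$. Let $\mathfrak g(U)$ consist of the elements of $\mathfrak g$ supported in $U$.

**Small elements.** Fix a Riemannian metric. An element of $G_L$ that is $C^1$-close to $1$ has the form $(\exp\circ\,\xi,f)$ for a small vector field $\xi$. Multiplying $(\xi,f)$ by $t$ gives an isotopy without enlarging the support. Multiplying it by a cutoff function cuts the element off.

**Good charts.** Identify the open unit ball of a chart with $\mathbb R^d$ by a radial diffeomorphism $r\mapsto R(r)$, where $R=r$ near $0$ and $R=\exp\exp(1/(1-r))$ near $1$. This is the flattening trick of Muller and Tsuboi. The functions $1/R$, $1/R'$ and $R/R'$ are flat at $r=1$. Hence the constant fields and the Euler field of $\mathbb R^d$ extend by zero to elements of $\mathfrak X_c(M)$. We call this copy of $\mathbb R^d$ a *good chart*.

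Choose good charts $U_1,\dots,U_N$ with disjoint closures, centred at the $x_i$. Then
$$\Omega=U_1\times\dots\times U_N=\mathbb R^{Nd}$$
is an open subset of $\Gamma_N$, with $\gamma=0$. There is a homomorphism $a\mapsto\tau_a$ from $\mathbb R^{Nd}$ to $G$ that acts on $\Omega$ by translations. Let $U[r]\subset M$ be the union of the $N$ cubes $(-r,r)^d\subset U_i$.

**Polynomials and jets.** Let $\mathrm{Pol}$ be the space of maps $\bigcup U_i\to\mathbb R^{d+1}$ that are polynomial of degree at most $k$ on each $U_i$. Fix $\chi\in C_c^\infty(U[3])$ equal to $1$ on $U[2]$. For small $p\in\mathrm{Pol}$ define $\hat p\in G$ by
$$\hat p(x,s)=(x,s)+\chi(x)p(x).$$

Every $g\in G_L$ close to $1$ is $\hat p h$, where $p$ is its Taylor polynomial at $\gamma$ and $h\in G_\gamma^{(k)}$. The maps $p\mapsto g\hat pG_\gamma^{(k)}$ therefore form an atlas on $\mathcal J$. They make it a countable covering of an open subset of the manifold of $k$-jets at $\gamma$, and smooth families in $G$ act smoothly on it. Likewise, $J$ is locally isomorphic to the Lie group $\bar J$ of $k$-jets of elements fixing each $x_i$.

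Put $\Omega_g=\Omega\cap g^{-1}\Omega$. The section $y\mapsto\tau_y$ identifies the part of $\pi_{N,\sigma}$ over $\Omega$ with $L^2(\Omega;K)$. For $y\in\Omega_g$ we then have
$$(\pi(g)\psi)(gy)=|\det D_yg|^{-1/2}\,c(g,y)\,\psi(y),\tag{2.1}$$
where
$$c(g,y)=\sigma(\tau_{-gy}\,g\,\tau_y).\tag{2.2}$$

**Least norm.** If $S$ is a semigroup of linear contractions of $H$ and $v\in H$, then the unique vector of least norm in the closed convex hull of $Sv$ is fixed by $S$. This observation is due to Alaoglu and Birkhoff.

## 3. Every representation is localized

Let $E(U)$ be the projection onto the $G(U)$-fixed vectors. Let $\mathcal F$ be the set of closed subsets of $M$, with the $\sigma$-algebra generated by the sets $\{F:F\cap U=\emptyset\}$, $U$ open.

**Theorem 3.1.** *For every unitary representation of $G$, continuous or not,*
$$E(U)E(V)=E(U\cup V).$$
*There is a unique projection-valued measure $P$ on $\mathcal F$ with $P\{F\cap U=\emptyset\}=E(U)$. It satisfies $\pi(g)P(A)\pi(g)^{-1}=P(gA)$. Every intertwiner between two representations intertwines their measures.*

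*Proof.* Put $T=U\cup V$. Choose a smooth $\rho:T\to[0,1]$ with $\rho=0$ on $T\setminus V$ and $\rho=1$ on $T\setminus U$. Choose a regular value $c\in(0,1)$, and let $W=\{\rho\ge c\}$. Let $S$ be the set of endpoints of isotopies $g_t$, compactly supported in $T$, with $g_tW\subset W$ for all $t$. It is a semigroup.

*Claim 1: $S\subset G(V)G(U)$.* Let $Z_t$ generate such an isotopy, supported in a compact set $L\subset T$. Multiply $Z_t$ by a smooth function equal to $1$ on $W$ and to $0$ on $\{\rho\le c/2\}$. The resulting flow $b_t$ lies in $G(V)$. It agrees with $g_t$ over $W$, because trajectories of $Z_t$ starting over $W$ stay there. So $b_t^{-1}g_t$ is supported in $L\cap\{\rho\le c\}$, which is a compact subset of $U$.

*Claim 2: $S$ generates $G(T)$.* Fix a compact $L\subset T$ and a compact neighbourhood $L'\subset T$ of it. Let $Y$ be $\nabla\rho$ multiplied by a nonnegative function in $C_c^\infty(T)$ equal to $1$ on $L'$. Let $w_t$ be its flow, and choose $\varepsilon>0$ with $w_tL\subset L'$ for $0\le t\le\varepsilon$.

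We have $Y\rho\ge0$ everywhere, with a positive lower bound on $L'\cap\{\rho=c\}$. Suppose $g_t$ is supported in $L$ and its generator $Z_t$ is uniformly small enough. Then the generator $\varepsilon Y+(w_{\varepsilon t})_*Z_t$ of $w_{\varepsilon t}g_t$ nowhere points out of $W$. So $w_\varepsilon g_1$ and $w_\varepsilon$ both lie in $S$. Subdividing time writes the endpoint of any isotopy supported in $L$ as a product of such elements $g_1$. This proves the claim.

Now let $v\in E(U)H$ and $v'\in E(V)H$. By Claim 1,
$$\langle\pi(g)v,v'\rangle=\langle v,v'\rangle\qquad(g\in S).$$
By Claim 2, the least-norm vector $v_0$ in the closed convex hull of $\pi(S)v$ is $G(T)$-fixed. Since $E(T)$ is constant on that hull, $v_0=E(T)v$. Hence $\langle v,v'\rangle=\langle E(T)v,v'\rangle$, which gives $E(V)E(U)=E(T)$.

In particular the projections commute. Take a countable base $\mathcal B$ of relatively compact open sets. Let $Q$ be the joint spectral measure of the $E(B)$ on $\{0,1\}^{\mathcal B}$, so that $E(B)=Q\{\omega_B=1\}$. Set
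$$F(\omega)=M\setminus\bigcup\{B:\omega_B=1\}.$$
For $Q$-almost every $\omega$, we have $\omega_B=1$ whenever $B$ is covered by finitely many $B'$ with $\omega_{B'}=1$. For such $\omega$, compactness shows that $F(\omega)\cap U=\emptyset$ exactly when $\omega_B=1$ for all $B$ with $\bar B\subset U$. This event has measure $\bigwedge_{\bar B\subset U}E(B)$, which equals $E(U)$ because isotopies have compact support.

So $P=F_*Q$ has the required values. The generating sets are closed under intersection, which gives uniqueness, covariance and the statement on intertwiners. ∎

The sets $\{|F|\ge n\}$ are measurable and invariant, and the induced $\sigma$-algebra on $\Gamma_N$ is its Borel algebra. The description of small elements gives the following *locality* property.

**(L)** If $g,g'\in G_L$ are $C^1$-close to $1$ and agree over an open set $V$, then $\pi(g)=\pi(g')$ on $P\{F\subset A\}H$ for every compact $A\subset V$.

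Indeed, $g^{-1}g'\in G(M\setminus A)$.

## 4. Bounding the number of points

For $Z\in\mathfrak g$, let $R(Z)$ be the projection onto $(\ker d\pi(Z))^\perp$.

**Lemma 4.1.**

(a) *Let $V_1,\dots,V_n$ be disjoint nonempty open sets. If $\prod(1-E(V_i))=0$, then $P\{|F|\ge n\}=0$.*

(b) *If $V$ is a coordinate ball and $0\ne B\in\mathfrak X_c(V)$, then $1-E(V)=\bigvee_{g\in G(V)}R(\mathrm{Ad}_gB)$.*

*Proof.* (a) The event that $F$ meets every $V_i$ is null. Its intersection with $\Gamma_n$ is open and nonempty, so countably many translates of it cover $\Gamma_n$. The same translates cover $\{|F|\ge n\}$.

(b) The vectors fixed by all these flows form a $G(V)$-invariant subspace. The kernel of the action on that subspace is a normal subgroup containing the flow of $B$. The group $\mathrm{Diff}_c(V)_0$ is simple by Thurston's theorem [T], so it lies in the kernel.

Hence the kernel contains the functions $(f\circ\mathrm{Fl}^X_t-f)/t$, and by continuity also $Xf$, for all $X,f$ compactly supported in $V$. Every $f_0\in C_c^\infty(V,\mathbb R)$ has the form $Xf$: take $X=f_0\partial_1$ and $f=x^1$ near $\operatorname{supp}f_0$. ∎

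**Proposition 4.2.** *Suppose $P\{|F|\ge n\}\ne0$. Then there are $B_1,\dots,B_n\in\mathfrak g$ with disjoint supports whose joint spectral measure has a nonzero absolutely continuous part. Each $B_i$ is conjugate to the field $\partial_1$ of a good chart.*

*Proof.* Take disjoint balls $V_i$, each containing the closure of a good chart. By Lemma 4.1 we can successively choose $G(V_i)$-conjugates $B_i$ of the fields $\partial_1$ with $\prod R(B_i)\ne0$. So the joint spectral measure does not vanish on $(\mathbb R\setminus0)^n$.

The flow of the conjugated Euler field in $V_i$ rescales $B_i$ by any positive factor and fixes the other $B_j$. On each open orthant the spectral measure is therefore quasi-invariant under the simply transitive action of $\mathbb R_{>0}^n$. Hence it is absolutely continuous there. ∎

Write $\mathfrak v(U)$ for the complexification of $\mathfrak X_c(U)$, and $\mathcal L_Y$ for the Lie derivative.

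**Lemma 4.3.** *Let $U$ be a coordinate ball. The non-unital algebra of operators on $\mathfrak v(U)$ generated by the $\mathcal L_Y$, $Y\in\mathfrak v(U)$, contains every compactly supported differential operator. For each nonzero finite-dimensional subspace $\Sigma\subset\mathfrak v(U)$, some such operator $A$ has $\dim A\Sigma=1$.*

*Proof.* We use a second difference of the kind exploited in [BF]:
$$\big(\mathcal L_{f^2Y}\mathcal L_{Y'}-2\mathcal L_{fY}\mathcal L_{fY'}+\mathcal L_Y\mathcal L_{f^2Y'}\big)Z=-2(Zf)\big((Y'f)Y+(Yf)Y'\big).$$
Both sides are unchanged when a constant is added to $f$. So it suffices to check the identity at a zero of $f$, where it follows from $\mathcal L_{fY}Z=f\mathcal L_YZ-(Zf)Y$.

Take $f=x^j$, and $Y'=\partial_j$ near $\operatorname{supp}Y$. We obtain the operator $Z\mapsto-2Z^j(Y+Y^j\partial_j)$. Since $Y\mapsto Y+Y^j\partial_j$ is bijective, the algebra contains all compactly supported bundle endomorphisms. Composing them with Lie derivatives along cut-off coordinate fields gives all compactly supported differential operators.

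Choose such an operator $A$ with $A\Sigma\neq0$ of least dimension, and choose $0\ne Z\in A\Sigma$. By minimality, any such operator that kills $Z$ kills $A\Sigma$. Let $V$ be a ball on which some component $Z^j$ has no zero. For $\zeta\in C_c^\infty(V)$ the operators
$$X\mapsto\zeta\,\big(X-(X^j/Z^j)Z\big),\qquad X\mapsto\zeta\,\partial_i(X^j/Z^j)\,\partial_1$$
kill $Z$. Hence every $X\in A\Sigma$ is a constant multiple of $Z$ on $V$. So $\dim\zeta A\Sigma=1$ for $\zeta\ne0$. ∎

**Proposition 4.4.** *If a nonzero $u\in\mathcal U(\mathfrak X_c(M))$ of degree $n$ annihilates a domain $\mathcal D$, then $P\{|F|\ge n\}=0$.*

*Proof.* We may assume $n\ge1$. The annihilator $I\subset\mathcal U(\mathfrak g)$ of $\mathcal D$ is a two-sided ideal. Write $u=\sum_aX_{a1}\cdots X_{an}$ plus terms of lower degree. By the Poincaré–Birkhoff–Witt theorem,
$$t=\sum_a\sum_{\nu\in S_n}X_{a\nu(1)}\otimes\dots\otimes X_{a\nu(n)}\ne0.$$
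View $t$ as a tensor field on $M^n$. By continuity it is nonzero at a point $(z_1,\dots,z_n)$ with distinct entries. Choose disjoint coordinate balls $W_i\ni z_i$, and fields $Y_i\in\mathfrak v(W_i)$ equal near $z_i$ to the Euler field centred there.

Apply $\operatorname{ad}Y_1\cdots\operatorname{ad}Y_n$ to $u$. Any term in which two of these derivations hit the same factor vanishes. So the terms of lower degree disappear. Up to sign, what remains is the image under multiplication of
$$t'=(\mathcal L_{Y_1}\otimes\dots\otimes\mathcal L_{Y_n})t\ \in\ \bigotimes\nolimits_i\mathfrak v(W_i).$$
At $(z_1,\dots,z_n)$ we have $t'=\pm t\ne0$.

The tensors in $\bigotimes\mathfrak v(W_i)$ whose products lie in $I$ thus form a nonzero space. It is stable under Lie derivatives in each slot separately. Applying Lemma 4.3 one slot at a time, we find a nonzero pure tensor in it. Applying bundle endomorphisms then gives balls $V_i\subset W_i$ with
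$$\mathfrak v(V_1)\cdots\mathfrak v(V_n)\subset I.$$
Bracketing with functions supported in $V_i$, and using again that every such function has the form $Xf$, we get $\mathfrak g(V_1)\cdots\mathfrak g(V_n)\subset I$.

For $Z_i\in\mathfrak g(V_i)$ the one-parameter groups commute. By the spectral theorem, $d\pi(Z_1)\cdots d\pi(Z_n)v=0$ implies $\prod R(Z_i)v=0$. As $\mathcal D$ is dense, $\prod R(Z_i)=0$. Lemma 4.1 finishes the proof. ∎

The next lemma uses a counting argument familiar from the theory of identities of vector fields; compare [KKM].

**Lemma 4.5.** *Condition (1) of Theorem A implies condition (2).*

*Proof.* Let $\mathrm{st}_n(A_1,\dots,A_n)=\sum_{\nu\in S_n}\operatorname{sgn}(\nu)A_{\nu(1)}\cdots A_{\nu(n)}$. Let the $A_j$ be differential operators of order at most $m$ on the given bundle. Locally $A_j=\sum_ba_j^bD_b$, where $D_b$ runs over a finite set of constant-coefficient matrix operators.

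Each coefficient of $A_1\cdots A_n$ is a universal linear combination of monomials $\prod_i\partial^{\alpha_i}a_i^{b_i}$ with $\sum|\alpha_i|\le mn$. Antisymmetrization turns such a monomial into $\det(\partial^{\alpha_i}a_j^{b_i})_{ij}$. This vanishes unless the pairs $(\alpha_i,b_i)$ are distinct. But at least half of them have $|\alpha_i|\le2m$, and there are only finitely many such pairs. So $\mathrm{st}_n=0$ for large $n$.

Now take $r$ pairs $X_i,Y_i$ of noncommuting vector fields, supported in $r$ disjoint balls. Grouping consecutive factors into commutators gives
$$\mathrm{st}_{2r}(X_1,Y_1,\dots,X_r,Y_r)=r!\prod\nolimits_i[X_i,Y_i]$$
in $\mathcal U(\mathfrak X_c(M))$. This element is nonzero, and for large $r$ it annihilates the domain. ∎

## 5. The imprimitivity theorem

**Theorem 5.1.** *A representation whose measure $P$ is concentrated on finite sets is a direct sum of jet representations.*

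Mackey's proof relies on Haar measure. Here the cocycle $c(g,y)$ is defined only for almost every $y$, with a null set depending on $g$, so it cannot simply be restricted to a stabilizer. We first construct $\sigma$ from the finite-dimensional family of polynomial maps. We then approximate general elements by patchworks of their Taylor polynomials.

Say that $\pi$ has *order $k$* if $\pi(g_n)\to1$ strongly for every $C^k$-null sequence. For a result related to the next lemma, see [S2].

**Lemma 5.2.** *If $P$ is concentrated on compact sets, then $\pi$ is a direct sum of representations of finite order.*

*Proof.* For $k\ge1$ let $S_k$ be the set of weak operator limits of $\pi(g_n)$ along $C^k$-null sequences. It is invariant under conjugation by $\pi(G)$. It is a semigroup by a diagonal argument, since the weak topology on contractions is metrizable.

The spaces $H_k$ of $S_k$-fixed vectors are therefore invariant, and they increase with $k$. Each has order $k$. Indeed, for $v\in H_k$ and a $C^k$-null sequence, weak compactness gives $\pi(g_n)v\to v$ weakly, hence in norm.

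It remains to show that $\bigcup H_k$ is dense. Let $v\in P\{F\subset A\}H$ with $A$ compact, let $L$ be a compact neighbourhood of $A$, and let $\varepsilon>0$. By continuity on $G_L$, there is a $k$ such that $\|\pi(g)v-v\|\le\varepsilon$ on a $C^k$-neighbourhood of $1$ in $G_L$.

A tail of any $C^k$-null sequence can be cut off to a $C^k$-null sequence in $G_L$ without changing it near $A$. By (L), $\|Tv-v\|\le\varepsilon$ for all $T\in S_k$. The least-norm argument now gives a vector of $H_k$ within $\varepsilon$ of $v$. ∎

*Proof of Theorem 5.1.* We may assume that $\pi$ has order $k$ and $P(\Gamma_N)=1$. For $N=0$ this says that $\pi$ factors through $\pi_0(G)$, so let $N\ge1$.

The Stone–von Neumann–Mackey theorem for $\mathbb R^{Nd}$ identifies $P(\Omega)H$ with $L^2(\Omega;K)$, where $P$ acts by multiplication and $\pi(\tau_a)$ by translation. By covariance, (2.1) holds for a Borel function $c(g,\cdot):\Omega_g\to\mathrm U(K)$, unique up to null sets. We give $\mathrm U(K)$ its Polish strong topology. The cocycle has three properties.

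- **(C1)** $c(\tau_a,\cdot)=1$, and $c(gh,y)=c(g,hy)c(h,y)$ for almost every $y$ with $y,hy,ghy\in\Omega$.
- **(C2)** If $g^{-1}g_n$ is $C^k$-null, then $c(g_n,\cdot)\to c(g,\cdot)$ in measure on compact subsets of $\Omega_g$.
- **(C3)** If $g,g'\in G_L$ are $C^1$-close to $1$ and agree over an open set $V$, then $c(g,y)=c(g',y)$ for almost every $y\in\Omega_g$ contained in $V$.

For (C2), apply (2.1) to functions $1_C\,\xi$ with $C$ compact and $\xi\in K$, and use $k\ge1$. Property (C3) is (L).

For $g$ near $1$ and $y$ near $0$, let $\theta(g,y)\in\bar J$ be the $k$-jet of $\tau_{-gy}g\tau_y$ at $\gamma$. It satisfies the cocycle identity everywhere. Below, neighbourhoods of $0$ and $1$ are shrunk finitely many times.

**Step 1: polynomials.** By (C2), $c(\hat p,y)$ has a version that is jointly Borel in $(p,y)$. Near the origin,
$$(p,y)\mapsto\big(y,\ \hat py,\ \theta(\hat p,y)\big)\in\Omega\times\Omega\times\bar J$$
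is a coordinate system, because a polynomial is determined by its Taylor coefficients at $y$.

For small $a,b$, the element $\tau_b\hat p\tau_a$ agrees over $U[1]$ with $\hat p'$ for some $p'\in\mathrm{Pol}$. By (C1) and (C3), $c(\hat p',y-a)=c(\hat p,y)$ almost everywhere. The coordinates of $(p',y-a)$ are $(y-a,\hat py+b,\theta(\hat p,y))$. So our function is almost everywhere invariant under small translations of the first two coordinates. By Fubini's theorem there is a Borel map $\sigma_0$, from a neighbourhood of $1$ in $\bar J$ to $\mathrm U(K)$, with
$$c(\hat p,y)=\sigma_0(\theta(\hat p,y))\quad\text{for almost every small }(p,y).\tag{5.1}$$

**Step 2: patchworks.** Let $g\in G_L$ be $C^k$-close to $1$, and write $g=\mathrm{id}+u$ over $U[1]$. For small $z\in\Omega$, let $T_zu\in\mathrm{Pol}$ consist of the Taylor polynomials of $u$ at the $N$ points of $z$. Tile each $U_i$ by cubes of side $r=1/j$. Let $y_r$ be the centre of the product cube containing $y$. We claim that, on a fixed neighbourhood of $y=0$,
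$$c\big(\widehat{T_{y_r}u},\,y\big)\longrightarrow c(g,y)\quad\text{in measure as }r\to0.\tag{5.2}$$
For each $r$ only finitely many polynomials occur, so the left side is defined almost everywhere.

Fix $\eta>0$. Choose $\beta\in C_c^\infty((-\tfrac12,\tfrac12)^d)$ equal to $1$ on the concentric cube of side $1-\eta$. Put
$$u_r(x)=u(x)+\sum_Q\beta\Big(\frac{x-x_Q}{r}\Big)\big(p_Q(x)-u(x)\big).$$
The sum runs over the cubes $Q\subset U[1]$, with centres $x_Q$, and $p_Q$ is the Taylor polynomial of $u$ at $x_Q$.

On $Q$, the derivatives of $p_Q-u$ of order $i\le k$ are $O(r^{k+1-i})$. Hence $\|u_r-u\|_{C^k}=O(r)$ for fixed $\eta$. For small $r$, replacing $u$ by $u_r$ therefore defines $g_r\in G$, and $g^{-1}g_r$ is $C^k$-null.

By (C2), $c(g_r,\cdot)\to c(g,\cdot)$ in measure. By (C3), $c(g_r,y)$ equals the left side of (5.2) on a proportion at least $(1-\eta)^{Nd}$ of each product cube. Since $\eta$ is arbitrary, (5.2) follows.

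**Step 3: $\sigma_0$ is multiplicative and continuous.** Fix a small $p$, and let $q$ range over a small ball in $\mathrm{Pol}$. Over $U[1]$ we have $\hat p\hat q=\mathrm{id}+u_q$, where
$$u_q=q+p\circ(\mathrm{id}+q')$$
and $q'$ is the $\mathbb R^d$-component of $q$. The maps $q\mapsto T_zu_q$ are thus $C^1$-close to the identity, uniformly in $z$. In particular, preimages of null sets under them are null. Put
$$\theta_r(q,y)=\theta\big(\widehat{T_{y_r}u_q},y\big),\qquad\theta_0(q,y)=\theta\big(\widehat{T_yu_q},y\big)=\theta(\hat p\hat q,y).$$
By (5.1) and (5.2), for almost every $q$ we have $\sigma_0(\theta_r(q,\cdot))\to c(\hat p\hat q,\cdot)$ in measure.

On the other hand, $\theta_r\to\theta_0$ uniformly. All these maps push Lebesgue measure forward to measures bounded by one fixed multiple of Haar measure. Indeed, for fixed $y$ each is a map $C^1$-close to the identity, followed by the projection onto the nonconstant Taylor coefficients at $y$. Lusin's theorem therefore gives $\sigma_0\circ\theta_r\to\sigma_0\circ\theta_0$ in measure. So for almost every $q$,
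$$c(\hat p\hat q,y)=\sigma_0(\theta(\hat p\hat q,y))\quad\text{for almost every small }y.$$

Combine this with (C1) and (5.1). The map $(p,q,y)\mapsto(\theta(\hat p,\hat qy),\theta(\hat q,y))$ is a submersion, so
$$\sigma_0(\alpha\alpha')=\sigma_0(\alpha)\sigma_0(\alpha')\quad\text{for almost every }(\alpha,\alpha')\text{ near }(1,1).$$
For a probability density $\psi$ supported near $1$, it follows that
$$\sigma_0(\alpha)=\int\psi(\alpha')\,\sigma_0(\alpha\alpha')\,\sigma_0(\alpha')^*\,d\alpha'$$
for almost every $\alpha$. Translation is continuous for convergence in measure, so the right side and its adjoint are strongly continuous in $\alpha$. We may therefore take $\sigma_0$ continuous, with values in $\mathrm U(K)$.

By (C2), formula (5.1) now holds for every small $p$ and almost every small $y$. Then (5.2) shows that, for every compact $L$ and every $g\in G_L$ sufficiently $C^k$-close to $1$,
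$$c(g,y)=\sigma_0(\theta(g,y))\tag{5.3}$$
for almost every $y$ in a fixed neighbourhood of $0$.

**Step 4: every $c(g,\cdot)$ has a continuous version.** After composing with translations, it suffices to prove this near $y=0$ for $g\in G_\gamma$. Put $h_b=g^{-1}\tau_bg$. Since $\tau_bg=gh_b$, formulas (C1) and (5.3) give
$$c(g,y)=c(g,h_by)\,\sigma_0(\theta(h_b,y))$$
for almost every small $(b,y)$. Change variables from $b$ to $z=h_by$, so that $b=gz-gy$. By Fubini's theorem there is a small $z$ such that
$$c(g,y)=c(g,z)\,\sigma_0\big(\theta(h_{gz-gy},y)\big)$$
for almost every small $y$. The right side is continuous in $y$.

**Step 5: induction.** For the continuous versions, (C1) and (5.3) hold everywhere. So $\sigma(h)=c(h,0)$ is a unitary representation of $G_\gamma$. Near $1$ in each $G_L\cap G_\gamma$ it equals $\sigma_0$ of the $k$-jet. It is therefore locally constant along isotopies with constant $k$-jet, and descends to a continuous representation of $J$. By (C1), formula (2.2) holds.

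Thus $\pi(g)$ and $\pi_{N,\sigma}(g)$ have the same compression to $L^2(\Omega;K)$, for every $g$. This subspace generates both representations, because countably many translates of $\Omega$ cover $\Gamma_N$. Hence
$$\sum\pi(g_j)\psi_j\longmapsto\sum\pi_{N,\sigma}(g_j)\psi_j,\qquad\psi_j\in L^2(\Omega;K),$$
preserves inner products and extends to a unitary equivalence. ∎

**Proposition 5.3.** *The measure $P$ of $\pi_{N,\sigma}$ is multiplication by indicator functions on $\Gamma_N$. The space $\mathrm{Hom}_G(\pi_{N,\sigma},\pi_{N',\sigma'})$ is zero if $N\ne N'$, and equals $\mathrm{Hom}_{G_\gamma}(\sigma,\sigma')$ if $N=N'$.*

*Proof.* The group $G(V)$ fixes every point of $\mathcal J$ over a configuration disjoint from $V$. So it fixes every $\Psi$ carried by those configurations.

Conversely, let $\Psi$ be $G(V)$-fixed. Then $A\mapsto\int_{\Gamma_N}|y\cap A|\,\|\Psi\|^2$ is a finite $G(V)$-invariant measure on $V$. It vanishes, since a small ball has arbitrarily many disjoint images in $V$. This identifies $E(V)$, and hence $P$.

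An intertwiner respects $P$, so it vanishes if $N\ne N'$. If $N=N'$, it is determined by its restriction to $L^2(\Omega;K)$. That restriction intertwines multiplications and translations, so it is $1\otimes A$ for a bounded operator $A$. By (2.1), (2.2) and continuity in $y$, the operator $A$ intertwines $\sigma$ and $\sigma'$. Conversely, every such $A$ acts pointwise as an intertwiner. ∎

## 6. Proof of Theorem A

Lemma 4.5 gives (1) $\Rightarrow$ (2). By Propositions 4.4 and 4.2, each of (2) and (3) implies $P\{|F|\ge n\}=0$ for some $n$. Theorem 5.1 and Proposition 5.3 then give (4). Proposition 5.3 also gives the assertions on irreducibility and equivalence.

**(4) $\Rightarrow$ (1).** Let $\mathcal D$ consist of the smooth equivariant functions $\Psi:\mathcal J\to K$ whose supports project to compact subsets of $\Gamma_N$. It is dense, since smooth vectors are dense in $K$. It is a domain, on which $\mathfrak g$ acts by vector fields on $\mathcal J$. For $0\ne\xi\in K$, the map $\Psi\mapsto\langle\Psi(\cdot),\xi\rangle$ into $C^\infty(\mathcal J)$ commutes with these vector fields. It is injective because $\sigma$ is irreducible.

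**(4) $\Rightarrow$ (3).** Let $Z_1,\dots,Z_n$ commute, and put $b_t=\exp\sum t_iZ_i$. For $e\in\mathcal J$, let $\kappa(e)$ be the kernel of the infinitesimal action $\mathbb R^n\to T_e\mathcal J$. It is constant on fibres and on $b$-orbits. So it defines a $b$-invariant Borel map from $\Gamma_N$ to the space $\mathrm{Gr}$ of subspaces of $\mathbb R^n$. Its image is $\sigma$-compact, since it is continuous on each set of constant rank.

The measure $\kappa_*P$ commutes with the spectral measure of $\pi\circ b$. Let $Q$ be their joint measure on $\mathrm{Gr}\times\mathbb R^n$. For a Borel map $t:\mathrm{Gr}\to\mathbb R^n$ and $\Psi\in\mathcal D$,
$$\Big(\int \exp\big(i\,\xi\cdot t(\kappa)\big)\,dQ(\kappa,\xi)\ \Psi\Big)(e)=\Psi\big(b_{-t(\kappa(e))}\,e\big).$$
This is clear for simple functions $t$, and follows in general by pointwise limits.

Take $t(\kappa)$ to be the orthogonal projection onto $\kappa$ of a fixed rational vector. The right side is then $\Psi(e)$. Varying the rational vector shows that $\xi\perp\kappa$ for $Q$-almost every $(\kappa,\xi)$.

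So the spectral measure is concentrated on $\bigcup_e\kappa(e)^\perp$. This set is the image of the smooth moment map $T^*\mathcal J\to\mathbb R^n$. It has Lebesgue measure zero when $n>2\dim\mathcal J$. ∎

The proof also shows that any representation satisfying (1), (2) or (3), irreducible or not, is a direct sum of jet representations with bounded $N$.

## 7. Proof of Theorem B

For a ball $V$, the algebra $\mathfrak g(V)$ is perfect, by Lemma 4.3 and the proof of Lemma 4.1(b). If $\operatorname{supp}\ell$ meets $n$ disjoint balls, then $\ell([\cdot,\cdot])$ is nonzero on each of $n$ commuting subalgebras, so its rank is at least $2n$. Conversely, a finitely supported distribution depends on a finite jet. So the finite-dimensional orbits are those of finitely supported functionals, as in [K].

Given such an orbit, choose a representative $\ell$ with support $\gamma$. Restrict it to $\{(X,f):X|_\gamma=0\}$. This gives a functional $\lambda$ on the Lie algebra of some $J_N^k$, whose coadjoint orbit is independent of the representative. Every $\lambda$ arises: extend it so that it is nonzero on a constant vector field at each $x_i$.

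Suppose $\ell,\ell'$ have support $\gamma$ and the same restriction. Their components $\ell_i,\ell_i'$ at $x_i$ differ by a covector, and we can treat the points separately. Grade the jets at $x_i$ by letting $\mathfrak g_j$, $j\ge-1$, consist of homogeneous vector fields of degree $j+1$ and homogeneous functions of degree $j$. Let $m$ be the largest degree on which $\ell_i$ is nonzero.

If $m=-1$, both components are nonzero covectors. They are conjugate under $\mathrm{GL}_d^+(\mathbb R)$, up to sign when $d=1$.

If $m\ge0$, take $Z\in\mathfrak g_{m+1}$, cut off near $x_i$. For degree reasons, its flow changes $\ell_i$ only by multiples of the covector $v\mapsto\ell_i(\partial_vZ)$. For $v\neq0$ the map $\partial_v:\mathfrak g_{m+1}\to\mathfrak g_m$ is onto. So no nonzero $v$ is killed by all these covectors, and they fill $T_{x_i}^*M$. Hence $\ell_i$ and $\ell_i'$ are conjugate. This proves the first assertion.

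For $M=\mathbb R$, linear interpolation shows that $J_N^k=\bar J$, which is diffeomorphic to a Euclidean space. The filtration by degree makes its adjoint representation triangular over $\mathbb R$. So it is an exponential solvable group. For such groups, Bernat's theorem [Be] says that Kirillov's map is a bijection from coadjoint orbits to the unitary dual. This map is compatible with the quotients $J_N^{k+1}\to J_N^k$. Theorem A completes the proof. ∎

## 8. Proof of Theorem C

Let $\pi$ be irreducible and have a character along $s$. We may assume $s(0)=1$. Let $A_\varepsilon=\pi_s(\psi_\varepsilon)$, where $\psi_\varepsilon$ is a fixed smooth probability density rescaled to have support in $|t|\le\varepsilon$. By the closed graph theorem there are $C,q$ with
$$\|A_\varepsilon\|_{\mathrm{HS}}^2\le C\varepsilon^{-q}\qquad(0<\varepsilon\le1).\tag{8.1}$$
Call a unit vector $v$ *$\varepsilon$-stable* if $\|\pi(s(t))v-v\|\le\frac12$ for $|t|\le\varepsilon$. Then $\|A_\varepsilon v\|\ge\frac12$. So an orthonormal family of $\varepsilon$-stable vectors has at most $4C\varepsilon^{-q}$ members.

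**Step 1: $\pi$ is a jet representation.** By Lemma 5.2, $\pi$ has some finite order $k$. Suppose $P\{|F|\ge n\}\ne0$. Take $B_i$ as in Proposition 4.2, and put $b_a=\exp\sum a_iB_i$. There is a unit vector $w$ whose spectral measure has a bounded density. Plancherel's theorem gives $\int|\langle\pi(b_a)w,v\rangle|^2da\le C_n\|v\|^2$ for all $v$. Hence
$$\int_{\mathbb R^n}\|A_\varepsilon\pi(b_a)w\|^2\,da\le C_n\|A_\varepsilon\|_{\mathrm{HS}}^2.\tag{8.2}$$

In a good chart, $\exp(\pm T\partial_1)$ is conjugate to $\exp(\pm\partial_1)$ by the Euler flow for time $\log T$. That flow acts on $C^k$ fields and functions on the closed unit ball with at most exponential growth. The $B_i$ have disjoint supports and are copies of one model field. So the norm of $\mathrm{Ad}(b_a)$ on $(\mathfrak g,\|\cdot\|_{C^k})$ is at most $C_n'(1+|a|)^\nu$, with $\nu$ independent of $n$.

Put $\varepsilon=T^{-\nu-1}$. For $|a|\le T$ and $|t|\le\varepsilon$, the element $b_a^{-1}s(t)b_a$ is the time-one map of a time-dependent field of $C^k$-norm $O(1/T)$. Since $\pi$ has order $k$, all these vectors $\pi(b_a)w$ are $\varepsilon$-stable once $T$ is large. Now (8.1) and (8.2) give $T^n=O(T^{q(\nu+1)})$. So $n\le q(\nu+1)$, and Theorem 5.1 gives $\pi\cong\pi_{N,\sigma}$.

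**Step 2: restrictions on $N$ and $\sigma$.** For $N=0$, both conditions in the theorem say that $\sigma$ is finite-dimensional. Let $N\ge1$.

Fix one chart $\mathbb R^d\subset M$. Let $\Omega'$ be the convex set of configurations $(y_1,\dots,y_N)$ in it with strictly increasing first coordinates. We may assume $\gamma\in\Omega'$. The jets of the translations $x_i\mapsto y_i$ lift to a section of $\mathcal J$ over $\Omega'$. In this trivialization the cocycle of $s(t)$ at $y$ is $\sigma(h)$, where $h\in J$ lies over the recentred jets of $s(t)$ at the $y_i$. As long as the path $s([0,1]t)y$ stays in $\Omega'$, we have $\operatorname{dist}(h,1)=O(|t|)$, uniformly for bounded $y$.

For $0<r\le1$ use the coordinates $y_1$ and $z_i=(y_i-y_1)/r$, $i\ge2$, on $\Omega'$. Their range does not depend on $r$. On compact subsets of that range, $s(t)$ is $O(|t|)$-close to the identity in $C^1$, uniformly in $r$.

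Fix a smooth compactly supported half-density $\varphi(y_1,z)$ of norm one. For a unit vector $\xi\in K$, let $v_{r,\xi}$ be the vector given by $\varphi\,\xi$ in these coordinates. For small $t$,
$$\|\pi(s(t))v_{r,\xi}-v_{r,\xi}\|\le C'|t|+\sup_{\operatorname{dist}(h,1)\le C'|t|}\|\sigma(h)\xi-\xi\|,\tag{8.3}$$
with $C'$ independent of $r$ and $\xi$.

If $N\ge2$, fix $\xi$ and let $r_j\to0$ rapidly. The vectors $v_{r_j,\xi}$ have disjoint supports and are all $\varepsilon$-stable for one $\varepsilon$. This contradicts (8.1), so $N=1$.

Let $\Delta\ge0$ be a Nelson Laplacian of $\sigma$, and let $K_\Lambda$ be its spectral subspace for $[0,\Lambda^2]$, $\Lambda\ge1$. By (8.3) there is $c>0$ such that $v_{1,\xi}$ is $(c/\Lambda)$-stable for every unit $\xi\in K_\Lambda$. So $\dim K_\Lambda=O(\Lambda^q)$, and $(1+\Delta)^{-j}$ is trace class for large $j$. For $\psi\in C_c^\infty(J)$ the operator $(1+\Delta)^j\sigma(\psi)$ is bounded. Hence $\sigma(\psi)$ is trace class.

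**Step 3: the converse.** Let $N=1$, and suppose every $\sigma(\psi)$ is trace class. Choose $Z_1,\dots,Z_m\in\mathfrak g$ whose $k$-jets span at every point of $M$, and put $s(t)=\exp\sum t_iZ_i$. Since $\mathcal J/J=M$ is compact, there is a ball about $0$ on which $t\mapsto s(t)^{-1}e$ is a submersion for all $e\in\mathcal J$. Restrict $s$ to this ball, which is diffeomorphic to $\mathbb R^m$.

Integrate along the fibres of these submersions. In local trivializations, $\pi_s(\psi)$ then has kernel $\sigma(\psi_{x,y})$, where $\psi_{x,y}\in C_c^\infty(J)$ depends smoothly on $(x,y)$. By the closed graph theorem, this kernel is smooth with values in the trace-class operators on $K$. Localize it by a finite partition of unity and expand it in a Fourier series in $(x,y)$. The coefficients decay rapidly in trace norm, so $\pi_s(\psi)$ is trace class. ∎
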